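\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem*{mainthm}{The Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\gL}{\Lambda}
\newcommand{\gS}{\Sigma}
\newcommand{\wt}{\widetilde}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Aspherical $4$-manifolds with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kazhdan's theorem of 1967 supplies closed aspherical manifolds whose fundamental groups have property (T), beginning in dimension $5$. In 1999 Fujiwara proved, assuming geometrization, that there are none in dimension $3$. This left dimension $4$. Hyperbolization produces a great many aspherical $4$-manifolds, but it also produces hypersurfaces in them, and these rule out property (T). Here we hyperbolize so as to leave some boundary, and then cap it off by gluing maps that destroy the hypersurfaces. We show that every non-elementary hyperbolic group with a finite $2$-dimensional classifying space maps onto the fundamental group of a closed aspherical $n$-manifold, for each $n\ge 4$. In particular, there are closed aspherical $4$-manifolds whose fundamental groups have property (T).
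\smallskip

\noindent
\textbf{AMS classification numbers}. Primary: 57K40, 22D55, 20F65,\\
Secondary: 20F55, 57P10
\end{abstract}

\section{Introduction}

A countable group has \emph{property} (T) if each of its isometric actions on a Hilbert space has a fixed point. The property passes to quotients and to subgroups of finite index. A group with property (T) has finite abelianization and does not split as an amalgam or HNN extension. (See \cite{bhv} for these facts.) More generally, it has no subgroup of codimension one \cite{nr}.

In which dimensions can the fundamental group of a closed aspherical manifold have property (T)? Dimensions $1$ and $2$ are clearly impossible. So is dimension $3$, by a theorem of Fujiwara \cite{fujiwara} together with Perelman's proof of geometrization. On the other hand, a torsion-free cocompact lattice in $\mathrm{SL}_3(\mathbb R)$ gives an example of dimension $5$, and other lattices give examples of larger dimension. No locally symmetric space gives one of dimension $4$. As far as we know, it has been open whether there is a $4$-dimensional example, or even a $4$-dimensional Poincar\'e duality group with property (T).

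The most flexible sources of aspherical manifolds are the reflection group trick of Davis \cite{davis83} and Gromov's hyperbolization, with its relative version \cite{dj,djw}. If a group $\gL$ has a finite $2$-dimensional classifying space, the reflection group trick makes $\gL$ a retract of the fundamental group of a closed aspherical $4$-manifold. Thus property (T) is easy to arrange for a subgroup. However, the walls of the reflections split the whole group. Similarly, Lafont and Ruffoni showed that strict hyperbolization yields virtually special groups \cite{lr}. (Manning and Ruffoni \cite{mr} have recently found aspherical $3$-dimensional \emph{pseudo}manifolds with hyperbolic fundamental groups that cannot be cubulated.) To get property (T) we shall make $\gL$ map \emph{onto} the fundamental group.

Our construction resembles the way Davis, Fowler and Lafont built nontriangulable aspherical manifolds in \cite{dfl}. They hyperbolize a manifold with boundary, and cap off the result with a second aspherical piece. The cap is attached by a homeomorphism that does not respect the structure used to hyperbolize, and so the union need not have that structure. For them the structure is a triangulation. For us it is the system of walls.

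We thicken a classifying space of $\gL$ and reflect in only part of the boundary. This gives an aspherical $4$-manifold $N$ with many boundary components, each the product of a circle and a surface. We cap them off with products of a circle and a handlebody, attached by high powers of Dehn twists. Unlike the caps in \cite{dfl}, these have compressible boundary. Each one expresses a few generators of $\pi_1(N)$ as long words in others. Because the words are long, the union is aspherical. The caps can be ordered so that, starting from $\gL$, every generator is eventually reached.

Several ingredients come from earlier work. Dehn filling was used to make aspherical $4$-manifolds by Ratcliffe and Tschantz, who obtained homology spheres in this way \cite{rt}; see also \cite{fm}. Our pattern of mirrors generalizes the $3$-colored ideal $24$-cell used in \cite{km}. Groups with property (T) were obtained as Dehn fillings of virtually free groups in \cite{lmw}. Our proof of asphericity follows the principle that the kernel of a deep filling is a free product \cite{dgo,sun}, in the form given to it in \cite{cmm}.

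\begin{mainthm}
Let $\gL$ be a non-elementary hyperbolic group that is the fundamental group of a finite aspherical $2$-complex. For each $n\ge 4$, some quotient of $\gL$ is the fundamental group of a closed, orientable, smooth, aspherical $n$-manifold.
\end{mainthm}

There are such groups $\gL$ with property (T), for instance random groups at a density between $1/3$ and $1/2$ \cite{ollivier,zuk,kk}. So the question above has the following answer.

\begin{corollary}
Let $n\ge 1$. There is a closed aspherical $n$-manifold whose fundamental group has property \textup{(T)} if and only if $n\ge 4$.
\end{corollary}

\section{The construction}

We work in the PL category; PL $4$-manifolds are smoothable.

\paragraph{A pseudomanifold.}
Thicken a finite aspherical presentation complex of $\gL$ to a compact oriented $4$-manifold $Q$ with handles of index $\le 2$. Then $Y:=\partial Q$ is connected and $\pi_1(Y)\to\gL$ is onto. Let $S$ be the compact oriented surface of genus $g$ with one boundary circle. Here $g$ is an absolute constant, chosen in the proof of Lemma~\ref{l:rules}.

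A torsion-free, non-elementary hyperbolic group contains a malnormal, quasiconvex free subgroup of rank $2$ \cite{kapovich}, and hence one of each finite rank. Let $H<\gL$ be one of rank $8g$. Let $V\subset Y$ be a regular neighborhood of a wedge of circles representing a basis of $H$. Write the handlebody $V$ as a ball with four copies $S_j\times[0,3]$ of $S\times[0,3]$ attached to it along disks in $S_j\times 0$, where $j\in\zz/4$. Accordingly,
\[
H=H_1*H_2*H_3*H_4,\qquad H_j:=\pi_1(S_j).
\]
Form a quotient $Z$ of $Y$ as follows. Collapse the union of the ball and the $S_j\times[0,1]$ to a point $z_0$. Collapse $S_j\times[2,3]$ to a point $y_j$. Project $S_j\times[1,2]$ onto $[1,2]$, which becomes an arc $z_0y_j$. Equivalently, $Z$ is obtained from the exterior of $V$ by attaching four $2$-handles and coning off the five boundary components. So $Z$ is an oriented $3$-manifold away from $z_0$ and the $y_j$.

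In the link of $z_0$ choose a disk meeting all four arcs in its interior. Take the cone on this disk and extend it by thin fingers along the arcs, as far as the $y_j$. We get a ball $B$ in a small neighborhood of the arcs, with connected complement. It has the form of a cone $z_0*\Delta$ on a disk $\Delta$, where the $y_j$ are interior points of $\Delta$ and the arcs are cone lines. Triangulate $\Delta$ by the sixteen triangles
\[
zy_jy_{j+1},\qquad y_jy_{j+1}w_j,\qquad y_jw_{j-1}v_j,\qquad y_jv_jw_j ,
\]
and give $B$ the cone triangulation. Its interior edges are $z_0z$ and the four $z_0y_j$. We call the edges $z_0y_j$ \emph{thick}. All other edges, now and later, are \emph{thin}.

The triangulation of $B$ extends to $Z$. Indeed, a stellar subdivision of $\partial B$ can be effected by gluing one or two tetrahedra to $B$. Do this until the five singular points have disjoint stars in the boundary. Removing the enlarged ball and cone neighborhoods of the five points leaves a compact $3$-manifold. Extend the triangulation over it, with its boundary a full subcomplex, and then cone.

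A triangulation is \emph{balanced} if its vertices are labelled by $1,2,3,4$ so that adjacent vertices have different labels. That of $B$ can be so labelled. By \cite[Theorem 3.1]{ikn}, such a labelling of a subcomplex of a $3$-complex extends to the whole complex after stellar subdivisions that leave the subcomplex unchanged. So $B$ is a subcomplex of a balanced triangulation $T_0$ of $Z$.

\paragraph{A subdivision.}
Regard a tetrahedron $abcd$ as a facet of the $4$-dimensional cross-polytope with antipodal pairs $\{a,a'\},\dots,\{d,d'\}$. To \emph{split} $abcd$ is to replace it by the other fifteen facets. We name these by their primed letters; thus $[c]=abc'd$ and $[ad]=a'bcd'$. Splitting preserves the boundary of the tetrahedron, keeps a triangulation balanced, and adds $2$ to the degree of each of the six old edges. Once $abcd$ has been split, we build a \emph{tower of height $h$ on $abd$} by splitting $[c]$, then splitting the new tetrahedron that contains $abd$, and so on, $h$ times in all. A tower on $acd$ is defined in the same way, starting from $[b]$.

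Put $\tau_1:=z_0y_1y_2w_1$. List the tetrahedra of $T_0$ outside $B$ as $\tau_2,\dots,\tau_m$, so that each shares a triangle with an earlier $\tau_i$. Let $D$ be the largest degree of an edge of $T_0$. Put $h_{m+1}=0$, and choose integers $h_m,\dots,h_1$ and an odd integer $p$ with
\begin{equation}\label{e:heights}
h_i\ge D(4h_{i+1}+3),\qquad p\ge D(4h_1+3)+2 .
\end{equation}
Define a subdivision $T$ of $T_0$ as follows.
\begin{enumerate}[\upshape (a)]
\item For $i\ge 2$, write $\tau_i=abcd$, where $abc$ is shared with an earlier tetrahedron. Split $\tau_i$ and build towers of height $h_i$ on $abd$ and on $acd$.
\item Write $\tau_1=abcd$ with $(a,b,c,d)=(y_1,y_2,z_0,w_1)$. Split $\tau_1$ and build a tower of height $h_1$ on $abd$ only.
\item Subdivide $z_0z$ into a path $z_0,z_1,\dots,z_p=z$. The star of $z_0z$ becomes the join of this path with the cycle $y_1y_2y_3y_4$. We call it the \emph{column}.
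\end{enumerate}
The simplicial complex $T$ is balanced, so each edge has even degree $2k\ge 4$. The thick edges have degree $6$ or $8$. Color a tetrahedron of $T$ black if the order of its labels agrees with the orientation of $Z$, and white otherwise. Tetrahedra that share a triangle have opposite colors.

\paragraph{Reflections.}
Cut $Z$ into neighborhoods of the vertices of $T$, tubes about the edges, and truncated tetrahedra. Pull this decomposition back to $Y$. The pieces of $Y$ are of three kinds.
\begin{enumerate}[\upshape (a)]
\item For each vertex there is a piece that we color red. It is a ball, except at $z_0$ and $y_j$, where it is a handlebody with fundamental group $H$ and $H_j$, respectively.
\item For each tetrahedron there is a black or white ball, which we still call a tetrahedron.
\item For each edge $e$ of degree $2k$ there is a \emph{tube} $I\times S_e$. Here $S_e$ is a disk if $e$ is thin and a copy of $S$ if $e$ is thick. The two ends lie in red pieces, and $\partial S_e$ is divided into $2k$ \emph{sides}, alternately black and white.
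\end{enumerate}
The colored pieces will be called \emph{faces}. Let $N$ be the union of eight copies of $Q$, indexed by $(\zz/2)^3$, where two copies whose indices differ only in the $i$th coordinate are glued along the faces of the $i$th color. Then $N$ is a compact orientable $4$-manifold. It has one boundary component $S^1\times\gS_e$ for each edge $e$, where $\gS_e$ is a closed surface made of four copies of $S_e$.

Lift the pieces to the universal cover $\wt Q$. They are contractible. Write $\gL_\alpha$ for the stabilizer of a lifted piece $\alpha$. For a tube $C\subset\wt Q$, let $O_C$ be the set of faces that meet $C$. It consists of some tetrahedra and two red faces $u,v$, the \emph{ends} of $C$. We have
\begin{equation}\label{e:stab}
\gL_u\cap\gL_v=\gL_C .
\end{equation}
This is clear for a thick edge, and for an edge with a nonsingular vertex. The only other edges are the $y_jy_{j+1}$. They lie in $B$, so $\gL_u$ and $\gL_v$ are conjugates of two different free factors within one conjugate of $H$, and they intersect trivially. By \eqref{e:stab}, a tube is determined by its ends.

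Call two faces of $\wt Q$ \emph{adjacent} if they are distinct and meet. A \emph{clique} is a set of pairwise adjacent faces; it has at most one face of each color.

\begin{lemma}\label{l:pattern}
Let $C$ be a tube in $\wt Q$.
\begin{enumerate}[\upshape (a)]
\item The intersection of a nonempty clique is contractible. If the clique lies in $O_C$, this intersection meets $C$ in a contractible set.
\item If $s$ is a face not in $O_C$, then the members of $O_C$ adjacent to $s$ form a clique.
\item If $C'$ is another tube, then $O_C\cap O_{C'}$ is a clique.
\end{enumerate}
\end{lemma}

\begin{proof}
A lifted tetrahedron meets at most one lift of any piece of $Y$, and a clique with more than one element contains a tetrahedron. So (a) follows from the fact that $T$ is a simplicial complex.

Let $u,v$ be the ends of $C$. A tetrahedron adjacent to both meets a tube with these ends, and so belongs to $O_C$. Hence a tetrahedron $s\notin O_C$ misses one end, say $v$. If $s$ is adjacent to a tetrahedron $\tau\in O_C$, their common triangle is opposite to $v$ in $\tau$. It is therefore the unique triangle of $s$ that omits the label of $v$. So there is at most one such $\tau$, and it is adjacent to $u$.

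Now suppose $s\notin O_C$ is red. Every tetrahedron of $O_C$ adjacent to $s$ has a triangle with corners $u,v,s$. At least one edge of this triangle is thin, so $\gL_u\cap\gL_v\cap\gL_s=1$ by \eqref{e:stab}. Thus there is only one such triangle, and the two tetrahedra on it are adjacent. This proves (b).

If $O_C$ contains two nonadjacent members of $O_{C'}$, then by (b) it contains every face adjacent to both. It follows that $O_C$ contains the ends of $C'$, so that $C=C'$.
\end{proof}

Let $W$ be the right-angled Coxeter group generated by the faces of $\wt Q$, in which adjacent faces commute. Write $W_J$ for the subgroup generated by a set $J$ of faces. Put
\[
\wt N:=(W\times\wt Q)/\!\sim,\qquad\text{where $(w,y)\sim(ws,y)$ for $y\in s$.}
\]
By Lemma~\ref{l:pattern}(a), $\wt N$ is contractible, and so is each of its boundary components (see \cite[\S\S8.2, 9.1, 11.1]{davisbook}). The colors define a homomorphism $W\rtimes\gL\to(\zz/2)^3$ that is trivial on $\gL$. Its kernel $\pi$ acts freely on $\wt N$ with quotient $N$. So $N$ is aspherical, its boundary components are $\pi_1$-injective, and $\pi=\pi_1(N)$ contains $\gL$.

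Let $C$ be a tube over $e$ with ends $u,v$. The stabilizer in $\pi$ of the boundary component containing $1\times C$ is
\begin{equation}\label{e:peripheral}
\pi\cap(W_{O_C}\rtimes\gL_C)=\langle x\rangle\times\pi_1(\gS_e),\qquad x:=uv .
\end{equation}

\paragraph{Aspherical fillings.}
A \emph{filling} of a component of $\partial N$ is a compact, orientable, aspherical $4$-manifold bounded by that component, such that the map on fundamental groups is onto but not injective. Fix a piecewise Euclidean metric on $Q$, and hence on $N$. A filling is \emph{$L$-deep} if every essential loop of the boundary that dies in the filling has length at least $L$.

\begin{lemma}\label{l:fill}
There is an $L$ such that attaching $L$-deep fillings to all components of $\partial N$ always gives an aspherical manifold.
\end{lemma}

We use a theorem of Clay, Mangahas and Margalit \cite[Theorem 1.6]{cmm} (see also \cite{spin}). Let a group $\pi$ act on a set $\ca$. Suppose given an equivariant family of symmetric functions $d_A:(\ca-\{A\})^2\to[0,\infty)$ satisfying the triangle inequality. Suppose also that the axioms of \cite{bbf} hold for some $\theta$:
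\begin{enumerate}
\item[(P0)] $d_A(A',A')\le\theta$.
\item[(P1)] $\min\{d_A(A',A''),\,d_{A'}(A,A'')\}\le\theta$ for distinct $A,A',A''$.
\item[(P2)] Given $A'$ and $A''$, only finitely many $A$ have $d_A(A',A'')>\theta$.
\end{enumerate}
The theorem provides a constant $L$ with the following property. Let $R_A$ be subgroups of the stabilizers, with $R_{\gamma A}=\gamma R_A\gamma^{-1}$, such that $d_A(A',rA')\ge L$ whenever $A'\neq A$ and $1\ne r\in R_A$. Then the group $R$ that they generate is the free product of the $R_A$, where $A$ ranges over a suitable set of representatives of the $R$-orbits in $\ca$.

\begin{proof}[Proof of Lemma~\ref{l:fill}]
Throughout, ``bounded'' and ``close'' refer to constants that depend only on $N$.

\emph{Projections in $\wt Q$.} The space $\wt Q$ is Gromov hyperbolic, and its pieces form a locally finite family of uniformly quasiconvex sets. Let $p_C$ denote the (set-valued) nearest point projection to a tube $C$. Call a piece $\alpha$ \emph{foreign} to $C$ if $\alpha\notin O_C\cup\{C\}$. In that case $\gL_\alpha\cap\gL_C=1$, because $H$ is malnormal in $\gL$ and the $H_j$ are its free factors. Up to $\gL$, there are only finitely many pairs of pieces within a given distance of each other. So the coarse intersection of $C$ with a foreign piece is bounded. The usual properties of quasiconvex sets now give the following.
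\begin{enumerate}[\upshape (i)]
\item If $\alpha$ is foreign to $C$, then $p_C(\alpha)$ is bounded.
\item If $C\ne C'$ and $y\in\wt Q$, then $p_C(y)$ is close to $p_C(C')$, or $p_{C'}(y)$ is close to $p_{C'}(C)$.
\item Given $y,y'\in\wt Q$, the sets $p_C(y)$ and $p_C(y')$ are close for all but finitely many $C$.
\end{enumerate}

\emph{Projections in $\wt N$.} Let $\ca$ be the set of components of $\partial\wt N$, each with its path metric. The Cayley graph $X$ of $W$ is the $1$-skeleton of a $\mathrm{CAT}(0)$ cube complex, so its convex sets have the Helly property. Each $A\in\ca$ is the image of $X_A\times C$, for a tube $C$ and a coset $X_A$ of $W_{O_C}$. This coset is convex in $X$. For $w\in X_A$ and $\alpha$ foreign to $C$, let $\langle w,\alpha\rangle\subset A$ be the image of $w\times p_C(\alpha)$. It is bounded, by (i).

If $\alpha$ meets $\beta$, then $\langle w,\alpha\rangle$ meets $\langle w,\beta\rangle$. Also, if $s\in O_C$ is red or meets $\alpha$, then $p_C(\alpha)$ is close to $s\cap C$, so
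\begin{equation}\label{e:step}
\text{$\langle w,\alpha\rangle$ is close to $\langle ws,\alpha\rangle$.}
\end{equation}

Say that a half-space $\hh$ of $X$ \emph{borders} $X_A$ if it is disjoint from $X_A$ and is joined to it by an edge $(w,ws)$ with $w\in X_A$. The face $s$ depends only on $\hh$ and is foreign to $C$. Let $\rho_A(\hh)$ be the union of the sets $\langle w,s\rangle$ over all such edges. The possible $w$ form a coset of $W_J$, where $J$ is the clique in Lemma~\ref{l:pattern}(b). So $\rho_A(\hh)$ is bounded, by \eqref{e:step}. If two different half-spaces border $X_A$ and intersect, then their walls cross. By the Helly property, both walls are then dual to edges at one vertex of $X_A$, and the corresponding faces are adjacent. So the projections of the two half-spaces intersect.

Let $A'\neq A$ have tube $C'$. If $X_{A'}$ misses $X_A$, let $\rho_A(A')$ be the union of the $\rho_A(\hh)$ over the bordering half-spaces that contain $X_{A'}$. Otherwise, let it be the union of the $\langle w,C'\rangle$ over $w\in X_A\cap X_{A'}$. In either case $\rho_A(A')$ is nonempty and bounded; in the second case this follows from Lemma~\ref{l:pattern}(c) and \eqref{e:step}. Put
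\[
d_A(A',A''):=\diam\big(\rho_A(A')\cup\rho_A(A'')\big).
\]
These functions are equivariant and symmetric, and they satisfy the triangle inequality and (P0).

If $\hh$ borders $X_A$ and meets $X_{A'}$, then $\rho_A(\hh)$ meets $\rho_A(A')$. We have just seen this when $X_A$ and $X_{A'}$ are disjoint. When they are not, the Helly property gives an edge $(w,ws)$ entering $\hh$ with $w\in X_A\cap X_{A'}$. Here $s\in O_{C'}$, so $s$ meets $C'$, as required. Every half-space disjoint from $X_A$ lies in a bordering one. Hence:
\begin{equation}\label{e:half}
\begin{gathered}
\text{if a half-space misses $X_A$ and meets both $X_{A'}$ and $X_{A''}$,}\\
\text{then $d_A(A',A'')$ is bounded.}
\end{gathered}
\end{equation}

\emph{Axiom} (P1). If a wall separates $X_A$ from $X_{A'}$, then $X_{A''}$ meets one of its sides, and \eqref{e:half} applies. Otherwise, choose $w\in X_A\cap X_{A'}$ nearest to $X_{A''}$. If $w\in X_{A''}$, apply (ii) to a point of the tube of $A''$. If not, let $(w,ws)$ be the first edge of a shortest path to $X_{A''}$. The half-space that it enters contains $X_{A''}$. By the choice of $w$, the face $s$ is not in both $O_C$ and $O_{C'}$. If it is in exactly one of them, apply \eqref{e:half}. If it is in neither, apply (ii) to a point of $s$.

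\emph{Axiom} (P2). Choose $b'\in X_{A'}$ and $b''\in X_{A''}$, and let $K$ be their convex hull, a finite set. Let $\Phi$ be the finite set consisting of the tubes of $A'$ and $A''$ and the faces that label edges of $K$. If $X_A$ misses $K$, then \eqref{e:half} applies. Otherwise the vertices $a',a''$ of $X_A$ nearest to $b',b''$ lie in $K$. The set $\rho_A(A')$ is close to $\langle a',\alpha'\rangle$ for some $\alpha'\in\Phi$: take the tube of $A'$ if $a'=b'$, and otherwise the label of the first edge of a geodesic from $a'$ to $b'$. Likewise $\rho_A(A'')$ is close to some $\langle a'',\alpha''\rangle$ with $\alpha''\in\Phi$.

Since $A$ is determined by $a'$ and its tube $C$, we may discard finitely many tubes. Discard those for which $O_C\cap\Phi$ contains a tetrahedron or two red faces. A geodesic from $a'$ to $a''$ has its labels in $O_C\cap\Phi$, so now either $a''=a'$ or $a''=a'u$ for an end $u$ of $C$. By \eqref{e:step} and (iii), $d_A(A',A'')$ is bounded for all but finitely many of the remaining tubes.

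\emph{Conclusion.} Take the constant $L$ given by the theorem. Let $M$ be obtained from $L$-deep fillings, and let $R_A$ be the corresponding kernels. A nontrivial element of $R_A$ moves every point of $A$ by at least $L$, so the theorem applies. By van Kampen's Theorem, $\pi_1(M)=\pi/R$. A nontrivial free factor is its own normalizer, so the stabilizer of $A$ in $R$ is $R_A$. Thus $\wt N/R$ is aspherical, and its fundamental group is the free product of those of its aspherical boundary components $A/R_A$. Hence $H_i(\wt N/R,\partial)=0$ for $i\ge 2$. The universal cover of $M$ is obtained from $\wt N/R$ by attaching to each boundary component the universal cover of a filling, which is contractible. So it is acyclic, and therefore contractible.
\end{proof}

\paragraph{Four ways to fill.}
Suppose fillings have been attached to $N$, giving $M$. Let $\Pi<\pi$ be the preimage of the image of $\gL$ in $\pi_1(M)$. Our aim is to make $\Pi=\pi$.

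Call two faces $s,t$ of $\wt Q$ of the same color \emph{equivalent} if $st\in\Pi$. This is a $\gL$-invariant equivalence relation. A set of tetrahedra is \emph{coherent} if any two of its members of the same color are equivalent. The union of two coherent sets is coherent if they share a black and a white tetrahedron.

We need one observation. Suppose a set $J$ of faces is a union of cliques of equal size. Suppose that one can pass between any two of these cliques by steps, each replacing one face by an equivalent one. Then
\begin{equation}\label{e:generate}
\pi\cap W_J\subset\Pi .
\end{equation}
Indeed, if a step replaces $E\cup\{s\}$ by $E\cup\{t\}$, then $\Pi s=\Pi t$, and so $\Pi W_{E\cup\{s\}}=\Pi W_{E\cup\{t\}}$. Thus the set $\Pi W_K$ is the same for all our cliques $K$. It is stable under right multiplication by $J$, so it contains $W_J$. Finally, $\pi\cap W_K=1$.

The tetrahedra that meet one component of $I\times\partial\wt S_e$, in a lifted tube, form a \emph{fan} of $e$. A fan is a cycle if $e$ is thin and a bi-infinite sequence if $e$ is thick. The group $\gL$ permutes the fans of $e$ transitively. We say that $e$ is \emph{full} if its fans are coherent. We say that $e$ is \emph{linked} if the two ends of each tube over $e$ are equivalent.

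\begin{lemma}\label{l:rules}
Let $e$ be an edge of degree $2k$, and let $L>0$. For each of the following statements that applies to $e$, there is an $L$-deep filling of $S^1\times\gS_e$ which makes it true, whatever the other fillings may be.
\begin{enumerate}[\upshape (A)]
\item For $e$ thin, with $k+1$ consecutive tetrahedra of a fan specified: if they are coherent, then $e$ is full.
\item For $e$ thin: if $e$ is full, then $e$ is linked.
\item For $e$ thin of degree $4$, with two opposite tetrahedra of a fan specified: if $e$ is linked, then they are equivalent.
\item For $e$ thick: $e$ is full and linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gS=\gS_e$. Suppose $\gS$ is expressed as the double of a connected surface $F$ with $\chi(F)\le 0$, so that $\gS=\partial(F\times I)$. Change this identification by the $q$th power of the product of the right Dehn twists about the components of $\partial F$. We get a handlebody $U_q$ bounded by $\gS$. The map $f_q:\pi_1(\gS)\to\pi_1(U_q)$ restricts to an isomorphism on $\pi_1(F)$.

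Each nontrivial element of $\pi_1(\gS)$ survives under $f_q$ for all large $q$. This idea goes back to Baumslag \cite{baumslag}. It is clear if $F$ is an annulus, and for loops that are homotopic into one of the two halves. Otherwise, give $F$ a hyperbolic metric with geodesic boundary. The image of the loop is homotopic to a broken geodesic, made of fixed geodesic arcs perpendicular to $\partial F$, joined by segments of $\partial F$ whose lengths tend to infinity with $q$. For large $q$ such a loop is essential.

Given $\xi\in H^1(\gS;\zz)$, attach $S^1\times U_q$ to $S^1\times\gS$, rotating the circles by a map $\gS\to S^1$ that represents $\xi$. In the notation of \eqref{e:peripheral}, the kernel of this filling is
\[
\{x^{-\xi(\gamma)}\gamma : \gamma\in\ker f_q\}.
\]
Only finitely many conjugacy classes in $\pi_1(\gS)$ have length below a given bound. So the filling is $L$-deep for large $q$, whatever $\xi$ is. Its kernel lies in $\Pi$.

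(A) Let $s_0,\dots,s_k$ be the specified tetrahedra. Cut the $2k$-gon $S_e$ along a chord joining the midpoints of sides $0$ and $k$. Reflection in the chord preserves the colors of the sides. So $\gS$ is the double of the union $F$ of the four halves with sides $0,\dots,k$, and $\pi_1(F)=\pi\cap\langle s_0,\dots,s_k\rangle$. Take $\xi=0$. If the $s_i$ are coherent, then $\pi_1(F)\subset\Pi$ by \eqref{e:generate}. Hence $\pi_1(\gS)=\pi_1(F)\cdot\ker f_q\subset\Pi$, and $e$ is full.

(B) Take $F$ as in (A). Choose $\xi$ to be $1$ on a nonseparating meridian $\mu$ of $U_q$. If $e$ is full, then $\mu\in\pi_1(\gS)\subset\Pi$ by \eqref{e:generate}. Since $x^{-1}\mu\in\Pi$, we get $x\in\Pi$.

(C) Here $S^1\times\gS$ is a $3$-torus. Its fundamental group has basis $x$, $s_0s_2$, $s_1s_3$, where $s_0,s_2$ are the specified tetrahedra. Attach $T^2\times D^2$ so as to kill $s_0s_2x^{-q}$, with $q$ large.

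(D) Here $k\le 4$. Identify $S$ with the one of its four copies in $\gS$ that has fundamental group $\gL_C\subset\Pi$. The four copies have $4k$ sides altogether. Of these, $2k$ lie on $\partial S$. The others are arcs $\gamma_1,\dots,\gamma_{2k}$ outside $S$, where $\gamma_i$ has the same endpoints as the $i$th side of $S$. If $(s_i)$ is a fan, then $s_{i-1}s_{i+1}$ is represented by a loop that runs once along $\gamma_i$ and otherwise lies in $S$. So it suffices to put these $2k$ loops and $x$ into $\Pi$.

Move the endpoints slightly so that the $\gamma_i$ are disjoint. If $g$ is large enough, there are simple closed curves $\eta_i,\mu_i,\eta_i'$ in $\gS$, for $0\le i\le 2k$, with the following properties.
\begin{enumerate}[\upshape (a)]
\item The curves $\mu_0$, $\eta_i$ and $\eta'_i$ lie in $S$. For $i\ge 1$, $\mu_i$ is the union of $\gamma_i$ and an arc in $S$.
\item The curve $\mu_i$ crosses each of $\eta_i$ and $\eta_i'$ once, and there are no other intersections.
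\item The complement of all the curves is connected.
\end{enumerate}
To see this, start with a disk in place of $S$, and draw in it a circle and $2k$ chords with the required endpoints. Remove each crossing by adding a handle. Make each of these $2k+1$ curves run over two more handles, whose belt circles are $\eta_i$ and $\eta'_i$. Then add handles joining the complementary regions. The number of handles used is bounded by an absolute constant, and this is our $g$. (Extra handles do no harm.)

The double of a planar surface contains a system with properties (b) and (c): take doubles of disjoint arcs joining distinct boundary circles in pairs, together with those circles, leaving at least one circle unused. By the classification of surfaces, any two such systems in $\gS$ differ by a homeomorphism. So $\gS$ is the double of a planar surface $F$, in such a way that the $\eta_i,\eta_i'$ are components of $\partial F$ and the $\mu_i$ are doubled arcs.

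Now $U_q$ has nonseparating meridians $\mu_i'$, obtained by twisting $\mu_i$ about $\eta_i$ and $\eta_i'$. Choose $\xi$ with $\xi(\mu_0')=1$. Since $\mu_0'\subset S$, we get $x\in\Pi$. Hence every $\mu_i'$, based by a path in $S$, lies in $\Pi$. For $i\ge 1$ it runs once along $\gamma_i$ and otherwise lies in $S$. Together with $\pi_1(S)\subset\Pi$, this gives the required loops.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
First let $n=4$. Take $L$ from Lemma~\ref{l:fill}. We shall go through the edges of $T$ and give each one a single $L$-deep filling from Lemma~\ref{l:rules}, at a moment when the hypothesis of the corresponding statement is already known. The resulting closed orientable manifold $M$ will be aspherical. To \emph{fire} an edge means to give it a filling of type (A). The interiors of the column and of the $\tau_i$ are open balls in $Y$. When we discuss one of them we work in a single lift, with the fans and red faces incident to that lift.

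\emph{Step 1: the column.} Use (D) on the thick edges. The fans of $z_0y_j$ and $z_0y_{j+1}$ share the two tetrahedra on the triangle $z_0y_jy_{j+1}$. So the four tetrahedra around $z_0z_1$ are coherent, and $z_0$ is equivalent to each $y_j$.

Suppose the tetrahedra of the column between $z_0$ and $z_i$ are coherent, and $z_{i-1}$ is equivalent to the $y_j$. Use (B) on $z_{i-1}z_i$. Then the edges $z_iy_j$ are linked. If $i<p$ they have degree $4$. Use (C) on each of them, to make $z_iz_{i+1}y_jy_{j+1}$ equivalent to $z_{i-1}z_iy_{j-1}y_j$. By induction, the column is coherent and all its vertices are equivalent.

The column contains $p$ consecutive tetrahedra around $y_jy_{j+1}$. By \eqref{e:heights}, there are at most $p-2$ others. So we can fire these four edges. The three edges of $y_1y_2z_0$ are now full.

\emph{Step 2: one split tetrahedron.} Suppose $abcd$ has been split, and that no facet other than $[b]$ or $[c]$ has been split again. Suppose $ab$, $ac$ and $bc$ are full. Their fans share the two tetrahedra on $abc$, so their union is coherent. It contains $[a]$, $[d]$, $[ad]$, $[bd]$ and $[cd]$, and also each of $[b]$ and $[c]$ that has not been split. Fire the following edges, from left to right.
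\[
\begin{array}{c|cccccccc}
\text{edge}&cd'&bd'&ad'&a'd'&a'c&a'b&a'b'&b'c'\\ \hline
\text{gain}&[abd]&[acd]&[bcd]&[abcd]&[ab]&[ac]&[abc]&[bc]
\end{array}
\]
None of them lies in $[b]$ or $[c]$, so each has degree $4$. When its turn comes, three of its tetrahedra are in our coherent set, and the fourth is the one listed below it. So all the facets that have not been split again are coherent.

Suppose $[c]=abc'd$ is the next tetrahedron to be split in a tower on $abd$. Then $ac'$ has degree $6$. Its fan contains $[bc]$, $[bcd]$, $[cd]$, followed by the tetrahedron on the other side of $abc'$, which is in the fan of $ab$. These four are coherent, so we can fire $ac'$. In the same way we fire $bc'$. Now $abc'd$ satisfies the hypotheses of this step, with $c'$ in place of $c$. The same holds for a tower on $acd$, with $b$ and $c$ interchanged.

\emph{Step 3: the tetrahedra $\tau_i$.} We treat $\tau_1,\dots,\tau_m$ in order. Suppose the edges of the triangle $abc$ of $\tau_i$ are full; for $i=1$ this was shown in Step 1. Apply Step 2 to $\tau_i$, and then up its towers. We find that the subdivided $\tau_i$ is coherent. In particular, its interior edges are full.

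Let $e$ be one of $ad,bd,cd$, or one of $ad,bd$ if $i=1$. Suppose $e$ has not yet been fired. Then $e$ is not one of the $y_jy_{j+1}$, and it lies in no earlier $\tau_j$. (The one exception is $z_0w_1$, around which $\tau_1$ has only three tetrahedra.) So at most $D(4h_{i+1}+3)$ tetrahedra around $e$ lie outside $\tau_i$, while at least $2h_i+3$ consecutive ones lie inside. By \eqref{e:heights} we can fire $e$.

Now all edges of $\tau_i$ are full if $i\ge 2$. If $i=1$, the edges of $y_1y_2w_1$ are full, and this is the only triangle of $\tau_1$ on $\partial B$. So the induction continues. Every edge of $T_0$, other than the five interior edges of $B$, lies in some $\tau_i$ with $i\ge 2$. Hence, at the end, every edge of $T$ is full.

\emph{Step 4: the red faces.} Use (B) on all the edges that remain. In no splitting did we fire $a'd$, $b'd$, $c'd$ or $b'd'$. So all interior vertices of $\tau_i$ are equivalent to $d$. In the last splitting of a tower on $abd$ we did not fire $ac'$ or $bc'$. So $a$ and $b$ are equivalent to $d$ as well. The same is true of $c$, by the other tower if $i\ge 2$, and by a thick edge if $i=1$. Together with Step 1, this shows that every edge of $T$ is linked.

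\emph{Step 5: generation.} The union of the tetrahedra is the complement in $Y$ of a regular neighborhood of a graph. So its fundamental group maps onto $\gL$, and any two tetrahedra of $\wt Q$ are joined by a gallery. Three consecutive tetrahedra in a gallery lie in a fan. Hence all black faces of $\wt Q$ are equivalent, and so are all white faces. By Step 4, so are all red faces.

A clique with three elements corresponds to a triangle together with one of its corners. Any two such cliques are joined by steps that change one face at a time. By \eqref{e:generate}, $\pi\cap W\subset\Pi$. Since $\pi=(\pi\cap W)\rtimes\gL$, we have $\Pi=\pi$. That is, $\gL\to\pi_1(M)$ is onto.

\emph{Step 6: higher dimensions.} If $T$ has $t$ tetrahedra, then the faces of $Q$ have $6t$ double and $6t$ triple intersections, all contractible. The fillings and their boundaries have Euler characteristic $0$. So
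\[
\chi(M)=\chi(N)=8\chi(Q)+2t-4\sum_{u\ \mathrm{red}}\chi(u).
\]
Replacing $p$ by $p+2$ adds eight tetrahedra and two red balls, and so adds $8$ to $\chi(M)$. Thus $b_2(M)$ can be made as large as we like.

Let $K$ be the kernel of $H^2(M;\zz)\to H^2(\gL;\zz)$. The number of generators of $H^2(M;\zz)/K$ is bounded in terms of $\gL$. So, when $b_2(M)$ is large, there are $n-4$ classes in $K$ which together map $H_2(M;\zz)$ onto $\zz^{n-4}$. Let $E$ be the principal $T^{n-4}$-bundle over $M$ with these Euler classes. It is a closed orientable aspherical $n$-manifold, and $\pi_1(E)$ is a central extension of $\pi_1(M)$ by $\zz^{n-4}$.

Since the classes lie in $K$, the surjection $\gL\to\pi_1(M)$ lifts to $\pi_1(E)$. The image of the lift generates $\pi_1(E)$ modulo a central subgroup, so it contains the commutator subgroup. By the exact sequence $H_2(M)\to\zz^{n-4}\to H_1(E)$, the commutator subgroup contains $\zz^{n-4}$. So the lift is onto.
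\end{proof}

\begin{remarks}
(a) What becomes of the hypersurfaces? Suppose $\gL$ has property (T). Then no finite cover of $M^4$ has positive first Betti number, or a fundamental group that splits. Moreover, no closed aspherical $3$-manifold maps $\pi_1$-injectively to $M^4$. Indeed, a subgroup of finite index in its fundamental group would have codimension one in $\pi_1(M^4)$ (cf.~\cite{kr}), contrary to \cite{nr}.

(b) Any other property of $\gL$ that passes to quotients is inherited in the same way. For example, any fixed point property of a non-elementary hyperbolic group with a finite $2$-dimensional classifying space holds for the fundamental group of some closed aspherical $n$-manifold, for every $n\ge 4$.

(c) Can $\pi_1(M^4)$ be hyperbolic? Our examples are not. The proof of Lemma~\ref{l:fill} shows that the fillings are $\pi_1$-injective, and each of their fundamental groups contains $\zz^2$. We do not know whether a hyperbolic group with boundary $S^3$ can have property (T). Nor do we know whether our groups with property (T) can be chosen to be residually finite.
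\end{remarks}

\end{document}
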